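\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}

\title{Volume as the unique measure of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37C40; Secondary 37A35, 37C10, 57M12}
\keywords{Measures of maximal entropy, volume-preserving flows, entropy rigidity, flexibility}

\begin{document}

\begin{abstract}
We construct a smooth volume-preserving flow of positive entropy, whose unique measure of maximal entropy is the volume, on every closed manifold of dimension at least five, on every closed orientable three-manifold, and on $\Sp^4$. In particular, a sphere carries such a flow exactly when its dimension is at least three. The same manifolds carry diffeomorphisms with this property. As an application, on each of them any two numbers $0<a\leq b$ are the metric and the topological entropy of a smooth ergodic volume-preserving flow.
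\end{abstract}

\maketitle

\section{Introduction}

Whether the topology of a manifold restricts the ergodic behavior of its conservative systems is an old theme of smooth dynamics. Anosov \cite{An} constructed ergodic flows on all closed manifolds of dimension at least three. Katok \cite{K1} constructed Bernoulli diffeomorphisms on all surfaces, and Brin, Feldman and Katok \cite{BFK} did so in higher dimensions. Following work of Brin \cite{Br}, examples with nonzero Lyapunov exponents were obtained by Dolgopyat and Pesin \cite{DP} for diffeomorphisms, and by Hu, Pesin and Talitskaya \cite{HPT} for flows. Thus the metric entropy $h_m$ of the volume can be positive on any of these manifolds. The constructions slow down a hyperbolic system near a singular set, and they do not give equality in the variational inequality $h_m\leq\htop$.

Equality is usually a sign of rigidity. It forces a negatively curved surface to have constant curvature, by a theorem of Katok \cite{K2}. It forces a smooth conservative Anosov flow on a three-manifold to be algebraic, as shown by Foulon \cite{Fo} in the contact case and by De Simoi, Leguil, Vinhage and Yang \cite{DLVY} in general. For automorphisms of complex projective surfaces with positive entropy, an absolutely continuous measure of maximal entropy occurs only in Kummer examples \cite{CD}. Smoothness matters here, since Parry's synchronization \cite{Pa} produces equality for conservative Anosov flows by a time change of low regularity. We study the following property.

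\begin{definition}[Volume-maximal systems]
A \emph{volume} on a closed manifold is a probability measure with a positive $C^\infty$ density. A $C^\infty$ flow or diffeomorphism is \emph{volume-maximal} if it has positive topological entropy and preserves a volume which is its unique measure of maximal entropy.
\end{definition}

By Moser's theorem \cite{Mo}, the choice of the volume does not affect existence. So the problem is to decide which manifolds carry volume-maximal systems. It belongs to the flexibility program of Bochi, Katok and Rodriguez Hertz \cite{BKRH}, according to which dynamical invariants should take all values allowed by the general inequalities, while rigidity may be expected at the extreme values. They discuss the realization of all pairs $(h_m,\htop)$ for three-dimensional Anosov flows. Our problem is the extreme case of the same question for general conservative systems on a given manifold. The known examples come from homogeneous systems, their blow-ups as in Katok and Lewis \cite{KL}, and the Kummer construction. To our knowledge, none was known on a sphere of dimension at least three.

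We prove that there is no topological obstruction in dimension at least five, nor for orientable manifolds in dimension three. We first obtain volume-maximal flows on $\Sp^3$ and $\Sp^4$ by a surgery on a periodic orbit of a linear suspension flow (Section \ref{s:surgery}). The flow on $\Sp^3$ leaves the figure-eight knot invariant, and branched coverings carry it to every closed orientable three-manifold (Section \ref{s:three}). Hence the conclusion of \cite{DLVY} fails on all these manifolds once the Anosov hypothesis is dropped. In dimension at least five we do use a slowdown, but we let a uniquely ergodic factor control it, so that all invariant measures are delayed by the same amount (Section \ref{s:high}). Since flows on surfaces have zero entropy \cite{Yo}, a sphere carries a volume-maximal flow if and only if its dimension is at least three. In Section \ref{s:pairs} we pass to diffeomorphisms and realize all pairs $0<h_m\leq\htop$ by flows. We do not settle the problem for arbitrary four-manifolds or for non-orientable three-manifolds. These cases are discussed in Section \ref{s:questions}.

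\section{Surgery on a periodic orbit}\label{s:surgery}

In this section we construct the flows on $\Sp^3$ and $\Sp^4$. Throughout the article, closed manifolds are connected, and the entropy of a flow is that of its time-one map. We write $h_\mu(X)$ for the entropy of the flow of a vector field $X$. Besides the variational principle, we use the following facts.

\begin{enumerate}
\item[(E1)] Entropy is affine, also with respect to integrals of invariant measures. In particular, a unique measure of maximal entropy is ergodic.
\item[(E2)] If $p$ is a continuous finite-to-one factor map between flows on compact metric spaces, then $\nu$ and $p_*\nu$ have the same entropy for every invariant probability $\nu$ \cite{LW}.
\item[(E3)] If $X$ preserves a probability $\mu$, $\rho>0$, and $I=\int\rho^{-1}d\mu<\infty$, then $\rho X$ preserves the probability $\nu=I^{-1}\rho^{-1}\mu$, and $h_\nu(\rho X)=h_\mu(X)/I$. This is Abramov's formula \cite{Ab,To}.
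\item[(E4)] Lebesgue measure is the unique measure of maximal entropy of a hyperbolic toral automorphism \cite{Be}.
\end{enumerate}

\begin{definition}[Linear suspensions]
For a hyperbolic matrix $A\in SL(n,\Z)$, let
$$N_A=(\T^n\times\R)\big/\,(x,s+1)\sim(Ax,s).$$
The \emph{suspension flow} is the flow of $\partial_s$. We denote by $O$ its periodic orbit $\{x=0\}$.
\end{definition}

Invariant probabilities of this flow correspond to invariant probabilities of $A$, with the same entropy. By (E4), the volume $dx\,ds$ is its unique measure of maximal entropy.

Assume that $A=e^L$ for a real matrix $L$, necessarily of trace zero. For small $\eps>0$, the map $(v,\theta)\mapsto[e^{-\theta L}v,\theta]$ identifies $\{v\in\R^n:|v|<\eps\}\times\R/\Z$ with a neighborhood of $O$. In these coordinates the volume is $dv\,d\theta$ and the flow is
$$\dot v=Lv,\qquad\dot\theta=1.$$
For $v\neq0$, put
\begin{equation}\label{e:coord}
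u=\frac{v}{|v|}\in\Sp^{n-1},\qquad z=|v|^{n/2}e^{2\pi i\theta}\in D\setminus\{0\},
\end{equation}
where $D=\{z\in\mathbb C:|z|<\eps^{n/2}\}$. Let $M_A$ be the closed manifold obtained by gluing $\Sp^{n-1}\times D$ to $N_A\setminus O$ through \eqref{e:coord}, and let $K=\Sp^{n-1}\times\{0\}$. Thus $M_A$ is the result of surgery on $O$, with the framing given by the path $e^{sL}$, $s\in[0,1]$.

The coordinates \eqref{e:coord} combine the volume-preserving blow-up of Katok and Lewis \cite{KL} with a collapse of boundary circles, as in Lerman's symplectic cut \cite{Le}.

\begin{proposition}\label{p:surgery}
Let $n\in\{2,3\}$. The suspension flow and the volume of $N_A\setminus O$ extend smoothly to $M_A$, and the extended flow is volume-maximal.
\end{proposition}

\begin{proof}
Let $q(u)=\langle Lu,u\rangle$. The derivative of $\log|v|$ along the flow is $q(u)$, so
\begin{equation}\label{e:field}
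\dot u=Lu-q(u)u,\qquad\dot z=\Big(\frac n2\,q(u)+2\pi i\Big)z.
\end{equation}
This vector field is smooth on all of $\Sp^{n-1}\times D$ and tangent to $K$. Write $r=|v|$. Since $|z|^2=r^n$, the area element of $D$ is $d^2z=\pi nr^{n-1}dr\,d\theta$. Hence
$$dv\,d\theta=r^{n-1}dr\,du\,d\theta=\frac1{\pi n}\,du\,d^2z,$$
which extends with a positive smooth density. We obtain a smooth flow on $M_A$ preserving a volume $m$.

The invariant set $K$ is a circle or a two-sphere, so the flow on it has zero entropy \cite{Yo}. On $M_A\setminus K=N_A\setminus O$ the flow is the suspension flow, with its original time. Therefore $m$ has positive entropy, and every other invariant probability on $M_A\setminus K$ has smaller entropy. The conclusion follows from (E1).
\end{proof}

It remains to recognize $M_A$ for two particular matrices. The first identification is classical. We include the argument because the framing matters.

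\begin{lemma}\label{l:eight}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let $L$ be its symmetric logarithm. Then $M_A$ is diffeomorphic to $\Sp^3$, and $K$ corresponds to the figure-eight knot.
\end{lemma}

\begin{proof}
Choose a smooth nondecreasing $\chi\colon\R\to\R$ which vanishes near $0$ and satisfies $\chi(y+1)=\chi(y)+1$. For $s\in[0,1]$, put $\chi_s(y)=sy+(1-s)\chi(y)$. Let $f_s\colon\T^2\to\T^2$ be the map $(x,y)\mapsto(x,y+\chi_s(x))$ followed by $(x,y)\mapsto(x+\chi_s(y),y)$. Then $f_1=A$, and near the origin $f_s$ is the linear map
$$P_s=\begin{pmatrix}1+s^2&s\\s&1\end{pmatrix}.$$
The map $f_0$ is the identity near the origin. It is the product of two Dehn twists of opposite handedness along curves which meet once.

The diffeomorphisms $f_0^{-1}f_s$ of the fibers identify $N_A$ with the mapping torus of $f_0$. They match the framing of $O$ given by the path $P_s$ with the product framing. Both $P_s$ and $e^{sL}$ join the identity to $A$ in the contractible set of positive definite symmetric matrices of determinant one, so they give the same framing. Consequently, $M_A$ is the open book whose page is a one-holed torus and whose monodromy is $f_0$, and $K$ is its binding. This open book is the plumbing of a positive and a negative Hopf band, which is the fibration of the figure-eight knot in $\Sp^3$.
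\end{proof}

\begin{theorem}\label{t:spheres}
The spheres $\Sp^3$ and $\Sp^4$ carry volume-maximal flows.
\end{theorem}

\begin{proof}
For $\Sp^3$, combine Proposition \ref{p:surgery} and Lemma \ref{l:eight}. For $\Sp^4$, take
$$A=\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix}.$$
Its characteristic polynomial is $t(t-1)^2-1$. Since $t(t-1)^2\leq4/27$ for $t\leq1$, there is exactly one real eigenvalue, and it is larger than one. The determinant is one, so the two non-real eigenvalues lie inside the unit circle. Thus $A$ is hyperbolic and has a real logarithm, and Proposition \ref{p:surgery} applies.

The two manifolds obtained from $N_A$ by surgery on $O$, one for each framing, are homotopy spheres of Cappell and Shaneson \cite{CS}. For this matrix both are diffeomorphic to $\Sp^4$, by the theorems of Akbulut and Kirby \cite{AK} and Gompf \cite{G1}; see also \cite{G2}.
\end{proof}

\section{Three-manifolds}\label{s:three}

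In this section we lift the flow on $\Sp^3$ to branched coverings. Carvalho, Oprocha and Rego \cite{COR} identified measures of maximal entropy on the two-sphere and on the Sierpi\'nski carpet by transporting them through a branched covering and through blow-ups of periodic orbits. We follow the measure in the same way. The additional point here is that the flow and the measure both remain smooth along the branch set.

From now on $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $\lambda>1$ is its larger eigenvalue. We need the following result of Hilden, Lozano and Montesinos.

\begin{theorem}[\cite{HLM}]\label{t:universal}
Every closed orientable three-manifold is a finite branched covering of $\Sp^3$, branched over the figure-eight knot.
\end{theorem}

\begin{lemma}\label{l:ergodic}
On every connected finite covering of $N_A\setminus O$, the lifted suspension flow is ergodic for the lifted volume.
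\end{lemma}

\begin{proof}
We use Mautner's argument. Let $e_\pm$ be eigenvectors of $A$ with eigenvalues $\lambda^{\pm1}$. The formulas
$$U^\pm_\tau[x,s]=[x+\tau\lambda^{\mp s}e_\pm,\,s]$$
define volume-preserving flows on $N_A$. If $\psi_t$ is the suspension flow, then
\begin{equation}\label{e:comm}
\psi_t\circ U^\pm_\tau\circ\psi_{-t}=U^\pm_{\tau\lambda^{\pm t}}.
\end{equation}
The $U^\pm$-orbits which meet $O$ fill a set of zero volume. Hence $U^\pm$ lift to measure-preserving flows defined almost everywhere on the covering, and \eqref{e:comm} holds for the lifts.

Let $F$ be an $L^2$ function on the covering which is invariant under the lift of $\psi$. By \eqref{e:comm},
$$\|F\circ U^\pm_\tau-F\|_2=\|F\circ U^\pm_{\tau\lambda^{\pm t}}-F\|_2$$
for every $t$, and the right side tends to zero as $t\to\mp\infty$. So the generators of all three flows annihilate $F$ in the sense of distributions. They span the tangent space at every point and the covering is connected. Therefore $F$ is constant.
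\end{proof}

\begin{theorem}\label{t:three}
Every closed orientable three-manifold carries a volume-maximal flow.
\end{theorem}

\begin{proof}
Let $M$ be such a manifold. By Lemma \ref{l:eight} and Theorem \ref{t:universal}, there is a finite branched covering $p\colon M\to M_A$, branched over $K$. Lift the smooth structure, the flow and the volume to $M\setminus p^{-1}(K)$, which is a connected finite covering of $N_A\setminus O$.

We extend them over $p^{-1}(K)$. Let $\gamma\in\R/2\pi\Z$ be the angle of $u\in\Sp^1$. Then \eqref{e:field} reads
$$\dot\gamma=c(\gamma),\qquad\dot z=(q(\gamma)+2\pi i)z$$
for smooth functions $c$ and $q$. A component of the preimage of $K\times(D\setminus\{0\})$ corresponds to a finite-index subgroup of $\Z^2$. A triangular basis of this subgroup gives coordinates $\alpha,\beta\in\R/2\pi\Z$ and $r>0$ in which $p$ is
$$\gamma=l_1\alpha,\qquad z=r\,e^{i(l_2\alpha+l_3\beta)},$$
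where $l_1,l_2,l_3$ are integers and $l_1,l_3\geq1$. Put $w=re^{i\beta}$. The corresponding component of $p^{-1}(K)$ is the circle $w=0$, and we take $(\alpha,w)$ as smooth coordinates near it. The lifted vector field is
$$\dot\alpha=\frac{c(l_1\alpha)}{l_1},\qquad
\dot w=\left(q(l_1\alpha)+\frac{i}{l_3}\Big(2\pi-\frac{l_2}{l_1}\,c(l_1\alpha)\Big)\right)w,$$
and the lifted volume is a positive constant multiple of $d\alpha\,d^2w$. Both are smooth at $w=0$. The smooth structure of a three-manifold is unique up to diffeomorphism. So, after normalization, we have a smooth flow on $M$ preserving a volume $m$, and $p$ is a continuous finite-to-one factor map.

By (E2) and Proposition \ref{p:surgery}, every invariant probability $\nu$ on $M$ has entropy at most $\log\lambda$, with equality exactly when $p_*\nu$ is the volume of $M_A$. Equality holds for $m$. If it holds for $\nu$, then $\nu(p^{-1}(K))=0$, and $\nu\ll m$ because $p$ is a local diffeomorphism outside $p^{-1}(K)$. By Lemma \ref{l:ergodic}, $\nu=m$.
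\end{proof}

\section{Manifolds of dimension at least five}\label{s:high}

In this section we place a time change of an algebraic flow on an open subset of full volume of a given manifold. We begin with the algebraic model.

\begin{definition}[The model flow]
Let $k\geq2$ and $W=N_A\times\T^{k-1}$, with its natural volume $m_W$. Let
$$\pi\colon W\to\T^k,\qquad\pi([x,s],y)=(s,y).$$
This is a flat $\T^2$-bundle whose transition maps are powers of $A$, so vector fields on the base have horizontal lifts. Fix a constant vector field $V_0=(1,\alpha_2,\dots,\alpha_k)$ on $\T^k$ with rationally independent coordinates. The \emph{model flow} is the flow of its horizontal lift $X_0$.
\end{definition}

The flow of $V_0$ is minimal, and its only invariant probability is the Haar measure, which we write as a volume form $\omega_0$.

\begin{lemma}\label{l:model}
The model flow has entropy $\log\lambda$, and $m_W$ is its unique measure of maximal entropy.
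\end{lemma}

\begin{proof}
The model flow is the suspension, with constant roof one, of $A\times R$, where $R$ is the translation of $\T^{k-1}$ by $(\alpha_2,\dots,\alpha_k)$. Since $R$ has zero entropy, an invariant probability $\mu$ of $A\times R$ has the entropy of its first marginal. By (E4), this is maximal exactly when that marginal is Lebesgue measure. In that case, condition a nontrivial character of $\T^{k-1}$ on the first coordinate. The result is an $L^2$ function $F$ with $F\circ A=\zeta F$ for some $\zeta\neq1$. Since $A$ is mixing, $F=0$. Hence $\mu$ is the product of the two Haar measures.
\end{proof}

Let $Z\subset\T^k$ be a nonempty compact smooth submanifold of codimension two without boundary, possibly disconnected. Put
$$B=\T^k\setminus Z,\qquad E=\pi^{-1}(B).$$
Polar coordinates around $Z$ make $B$ the interior of a compact connected manifold $\bar B$, whose boundary is the unit normal bundle of $Z$. The inclusion of $B$ extends to a smooth map $\bar B\to\T^k$ sending $\partial\bar B$ to $Z$. In the same way, $E$ is the interior of a compact connected manifold $\bar E$.

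\begin{proposition}\label{p:slow}
Let $M$ be a closed manifold of dimension $k+2$. If $\bar E$ embeds smoothly in $M$, then $M$ carries a volume-maximal flow.
\end{proposition}

\begin{proof}
We first describe the plan. We enlarge $E$ to an open subset of full volume of $M$, and arrange that the volume of $M$ is uniform along the fibers of $\pi$. Then we deform the flux form of $V_0$ until it is so small near infinity that the lifted vector field extends by zero to $M$. Making a conservative system flat along a singular set is the method of \cite{An,K1}. Since we do this on the base only, the resulting time change is constant on each fiber. Unique ergodicity of the base then shows that it changes the entropy of no invariant measure. Fix a volume $m$ on $M$.

\smallskip
\emph{Step 1: an open set of full volume.} Regard $\bar E$ as a submanifold of $M$, and let $P$ be the closure of its complement. Each component of $P$ has nonempty boundary. Hence there is a Morse function $P\to[0,\infty)$ which has $\partial P$ as its regular zero level and has no critical point of index zero \cite[Theorem 8.1]{Mi}. The ascending gradient trajectories issuing from $\partial P$ give an open embedding of $\partial P\times[0,\infty)$ in $P$. The union $U$ of $\bar E$ with its image is open in $M$ and diffeomorphic to $E$. The descending trajectory of any point of $M\setminus U$ converges to a critical point of positive index. So $M\setminus U$ lies in finitely many submanifolds of positive codimension, and $m(U)=1$.

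Two volume forms with the same finite total mass on a connected oriented open manifold are related by a diffeomorphism, by the theorem of Greene and Shiohama \cite{GS}. Therefore there is a diffeomorphism
$$\Phi\colon E\to U\qquad\text{with}\qquad\Phi_*m_W=m.$$

\smallskip
\emph{Step 2: vector fields which extend to $M$.} A closed $(k-1)$-form $\eta$ on $B$ determines a vector field $V_\eta$ by $\iota_{V_\eta}\omega_0=\eta$, and this field preserves $\omega_0$. Its horizontal lift preserves $m_W$, as one sees in a flat local trivialization. Let $Y_\eta$ be the image of this lift under $\Phi$. It is a divergence-free vector field on $U$.

Fix a collar $\partial\bar B\times[0,1]$ of $\bar B$, with coordinate $t$ vanishing on the boundary. For $j\geq1$, let
$$B_j=\partial\bar B\times\Big[\frac1{j+1},\frac1j\Big],\qquad Q_j=\Phi(\pi^{-1}(B_j)).$$
The sets $Q_j$ are compact subsets of $U$. We measure derivatives with fixed Riemannian metrics on $\bar B$ and $M$. The map $\eta\mapsto Y_\eta$ is pointwise linear with smooth coefficients. Hence there are numbers $\eps_j>0$ such that
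\begin{equation}\label{e:decay}
\|\eta\|_{C^j(B_j)}\leq\eps_j
\end{equation}
implies $\|Y_\eta\|_{C^j(Q_j)}\leq j^{-1}\dist(Q_j,M\setminus U)$.

Suppose that \eqref{e:decay} holds for all large $j$. A point of $U$ which approaches $M\setminus U$ lies in sets $Q_j$ with $j\to\infty$. So $Y_\eta$ and each of its derivatives are $o(\dist(\cdot,M\setminus U))$. By induction on the order of differentiation, the extension of $Y_\eta$ by zero is a $C^\infty$ vector field on $M$. It preserves $m$, and its flow leaves $U$ invariant.

\smallskip
\emph{Step 3: flattening the flux.} Let $\eta_0=\iota_{V_0}\omega_0$, pulled back to $\bar B$. Its restriction to $\partial\bar B$ vanishes, because it has degree $k-1$ and $\dim Z=k-2$. So in the collar
$$\eta_0=dt\wedge\xi_t+t\,\zeta_t,$$
where $\xi_t$ and $\zeta_t$ are forms on $\partial\bar B$ depending smoothly on $t\in[0,1]$.

Let $\sigma$ be an increasing diffeomorphism of $(0,1]$ which is the identity near $1$. Let $g\colon B\to B$ be $(y,t)\mapsto(y,\sigma(t))$ in the collar and the identity elsewhere. The closed form $\eta=g^*\eta_0$ is given in the collar by
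$$\eta=\sigma'(t)\,dt\wedge\xi_{\sigma(t)}+\sigma(t)\,\zeta_{\sigma(t)}.$$
Let $\delta_j$ be the $C^{j+1}$ norm of $\sigma$ on $[1/(j+1),1/j]$. If $\delta_j\leq1$, then $\|\eta\|_{C^j(B_j)}\leq C_j\delta_j$, with $C_j$ independent of $\sigma$. We can make $\delta_j$ smaller than any prescribed positive sequence for all large $j$. Indeed, near $0$ take for $\sigma'$ a locally finite sum of bump functions with sufficiently small positive coefficients. Extend it positively, so that it equals one near $1$ and has integral one. We choose $\sigma$ in this way so that \eqref{e:decay} holds for all large $j$, and we let $Y$ be the resulting smooth vector field on $M$.

Define a positive function $\rho$ on $B$ by $g_*\omega_0=\rho^{-1}\omega_0$. Then
\begin{equation}\label{e:mass}
g_*V_\eta=\rho V_0,\qquad\int_B\rho^{-1}\omega_0=1.
\end{equation}
We also write $\rho$ for $\rho\circ\pi$. The map $g$ is isotopic to the identity. Parallel transport along the isotopy lifts it to a diffeomorphism $\tilde g$ of $E$. Since the bundle is flat, $\tilde g$ preserves the horizontal distribution and the area of the fibers. Therefore $\tilde g\circ\Phi^{-1}$ sends $Y|_U$ to $\rho X_0$ and sends $m$ to $\rho^{-1}m_W$. In particular, $\rho X_0$ is complete on $E$.

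\smallskip
\emph{Step 4: entropy.} Let $\nu$ be an invariant probability of $\rho X_0$ on $E$. Almost every point is recurrent in both time directions, so the integral of $\rho$ along each half of its orbit diverges. Its entire $X_0$-orbit therefore lies in $E$ and coincides with its $\rho X_0$-orbit. On the set of such orbits the two flows are time changes of each other. Hence the measure $\mu=\rho\nu$, regarded as a measure on $W$, is invariant under the model flow.

The measure $\pi_*\mu$ is $V_0$-invariant and finite on compact subsets of $B$. By minimality, finitely many translates of a small ball in $B$ under the flow cover $\T^k$, so $\pi_*\mu$ is finite. By unique ergodicity, $\pi_*\mu=c\,\omega_0$ for some $c>0$. Since $\rho$ is constant on the fibers, \eqref{e:mass} gives
$$1=\nu(E)=\int\rho^{-1}d\mu=c\int_B\rho^{-1}\omega_0=c.$$
Thus $\mu$ is a probability and $\int\rho^{-1}d\mu=1$. By (E3) and Lemma \ref{l:model},
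$$h_\nu(\rho X_0)=h_\mu(X_0)\leq\log\lambda,$$
with equality if and only if $\nu=\rho^{-1}m_W$.

So $m$ has entropy $\log\lambda$ for $Y$, and every other invariant probability on $U$ has smaller entropy. The set $M\setminus U$ consists of fixed points. By (E1), the flow of $Y$ is volume-maximal.
\end{proof}

We now choose $Z$ so that $E$ fits in a chart. The idea of embedding a toral suspension with codimension two in Euclidean space is due to Brin \cite{Br}.

\begin{lemma}\label{l:embed}
If $k\geq3$, then $Z$ can be chosen so that $\bar E$ embeds smoothly in $\R^{k+2}$.
\end{lemma}

\begin{proof}
The torus $\T^3$ is obtained by zero-framed surgery on the Borromean rings $\Gamma\subset\Sp^3$. Let $Z_3\subset\T^3$ be the union of the cores of the three attached solid tori, so that $\T^3\setminus Z_3$ is diffeomorphic to $\Sp^3\setminus\Gamma$. The first ring is unknotted, and its complement is $\Sp^1\times\R^2$. This gives an open embedding
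$$(f_1,f_2)\colon\T^3\setminus Z_3\to\Sp^1\times\R^2.$$
The cohomology class of $f_1$ is the linking number with the first ring. It is one on a meridian of that ring and zero on the three surgery longitudes. Hence it extends to a primitive class in $H^1(\T^3;\Z)$. After a linear change of coordinates, we may assume that $f_1$ is homotopic to the first coordinate of $\T^3$.

Put $Z=Z_3\times\T^{k-3}$. Then $E=E_3\times\T^{k-3}$, where $E_3$ is the pullback of the bundle $N_A\to\Sp^1$ by the first coordinate of $\T^3\setminus Z_3$. Homotopic maps give isomorphic pullbacks, so $E_3$ is diffeomorphic to the pullback by $f_1$. The latter is an open subset of $N_A\times\R^2$.

Every closed orientable three-manifold embeds in $\R^5$, by a theorem of Hirsch \cite{Hi}. The normal bundle of a closed oriented submanifold of codimension two in Euclidean space is trivial. So $N_A\times\R^2$ embeds in $\R^5$. Also, $\R\times\T^{k-3}$ embeds in $\R^{k-2}$. Consequently $E$ embeds in $\R^{k+2}$. Finally, $\bar E$ embeds in $E$ by shrinking a collar.
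\end{proof}

\begin{theorem}\label{t:high}
Every closed manifold of dimension at least five carries a volume-maximal flow. So does $M\#(N_A\times\Sp^1)$, for every closed four-manifold $M$.
\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{l:embed} and Proposition \ref{p:slow}. For the second, take $k=2$ and let $Z$ be a point. Then $\bar E$ embeds in the complement of a ball in $W=N_A\times\Sp^1$, and hence in $M\#W$.
\end{proof}

\section{Diffeomorphisms and prescribed entropies}\label{s:pairs}

In this section $M$ is any of the manifolds in Theorems \ref{t:spheres}, \ref{t:three} and \ref{t:high}. We denote by $X$ the vector field constructed there, by $\varphi_t$ its flow, by $m$ its invariant volume, and by $h>0$ its entropy.

\begin{theorem}
For all but countably many $t>0$, the diffeomorphism $\varphi_t$ is volume-maximal. In particular, $M$ carries a volume-maximal diffeomorphism isotopic to the identity.
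\end{theorem}

\begin{proof}
The flow is ergodic for $m$, so $\varphi_t$ is ergodic for all but countably many $t$ \cite{PS}. Fix such a $t>0$. Both the topological entropy of $\varphi_t$ and its entropy with respect to $m$ equal $th$. Let $\nu$ be any measure of maximal entropy of $\varphi_t$. The measure
$$\bar\nu=\frac1t\int_0^t(\varphi_s)_*\nu\,ds$$
is invariant under the flow, and by (E1) it has entropy $th$ for $\varphi_t$. Hence $\bar\nu=m$. Each $(\varphi_s)_*\nu$ is $\varphi_t$-invariant and $m$ is ergodic for $\varphi_t$. So $(\varphi_s)_*\nu=m$ for almost every $s$, and thus $\nu=m$.
\end{proof}

Once the extreme case is available, the other pairs of entropies are reached by time changes.

\begin{theorem}
For all $0<a\leq b$ there is a $C^\infty$ flow on $M$ which preserves an ergodic volume and has metric entropy $a$ and topological entropy $b$.
\end{theorem}

\begin{proof}
We first note that $X$ has an invariant probability $\nu_0$ of positive entropy which is singular with respect to $m$. A Markov partition provides an ergodic measure of positive entropy, different from Lebesgue measure, for the toral automorphism used in the construction. Its suspension gives no mass to $O$. In Section \ref{s:surgery} we take this suspension, and in Section \ref{s:three} we lift it with equal weights on the sheets. In Section \ref{s:high} we multiply it by the Haar measure of $\T^{k-1}$. The product projects to $\omega_0$, and $\omega_0$-almost every $V_0$-orbit avoids $Z$, which has codimension two. Dividing the product by $\rho$ and transporting it to $U$ gives $\nu_0$, by \eqref{e:mass} and (E3).

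Let $r$ be a positive smooth function on $M$. The vector field $X/r$ preserves the normalization of $rm$, which is an ergodic volume. By (E3), its metric and topological entropies are
$$a(r)=\frac{h}{\int r\,dm},\qquad b(r)=\sup_\nu\frac{h_\nu(X)}{\int r\,d\nu},$$
where $\nu$ runs over the invariant probabilities of $X$. Both are continuous with respect to the uniform norm of $\log r$. The quotient $b(r)/a(r)$ equals one for $r=1$, and
$$\frac{b(r)}{a(r)}\geq\frac{h_{\nu_0}(X)}{h}\cdot\frac{\int r\,dm}{\int r\,d\nu_0}.$$
The right side is unbounded because $\nu_0$ and $m$ are mutually singular. The set of positive smooth functions is convex, so $b(r)/a(r)=b/a$ for some $r$. Multiplying $r$ by a constant makes $a(r)=a$ and $b(r)=b$.
\end{proof}

\section{Further remarks and questions}\label{s:questions}

Our two constructions leave a gap in low dimensions. Theorem \ref{t:universal} concerns orientable manifolds only. In dimension four, the manifold $E$ of Section \ref{s:high} contains a closed hypersurface and a loop which cross exactly once. So it embeds in no closed manifold with $H_1(M;\Z/2)=0$, and Proposition \ref{p:slow} cannot reach any simply connected four-manifold.

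\begin{question}
Does every closed four-manifold carry a volume-maximal flow? Does every closed non-orientable three-manifold?
\end{question}

The flows of Sections \ref{s:surgery} and \ref{s:three} are not mixing, since $e^{2\pi is}$ is an eigenfunction. The flows of Section \ref{s:high} have a nontrivial factor of zero entropy, and that factor is what makes the slowdown harmless. Thus none of our volume-maximal examples is Bernoulli, in contrast with those of \cite{DP,HPT}.

\begin{question}
Does every closed manifold of dimension at least five carry a volume-maximal diffeomorphism which is Bernoulli, or which has no zero Lyapunov exponent?
\end{question}

\end{document}
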